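# Loop spaces and rational singularities: the Gaitsgory–Rozenblyum conjecture and its singular extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Gaitsgory and Rozenblyum that the derived loop space of a smooth affine variety is classical. More generally, the loop space and the formal loop space of an affine local complete intersection with rational singularities are classical. For isolated complete intersection singularities this is sharp: the formal loop space is classical if and only if the singularities are rational.

## 1. Introduction

Let $Z$ be an affine scheme of finite type over a field $k$ of characteristic zero. Its *loop space* is the functor on connective derived $k$-algebras
$$LZ(A)=Z\big(A((t))\big).$$
The *formal loop space* $\mathcal LZ\subset LZ$ consists of the loops $x$ such that, for every regular function $\varphi$ on $Z$, the polar coefficients of $\varphi(x)$ are nilpotent in $H_0A$. This is Hennion's $\mathcal L^1(Z)$ [He], the derived enhancement of the formal loop space of Kapranov and Vasserot [KV].

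A functor on derived rings is *classical*, or 0-coconnective, if it is the left Kan extension of its restriction to discrete rings. For loop spaces, this means that the derived object is the usual ind-scheme. In particular, the two have the same quasi-coherent sheaves and the same deformation theory.

### Previous results

Gaitsgory and Rozenblyum conjectured that $LZ$ is classical for every smooth affine $Z$ [GR, Conjecture 9.2.10]. They proved this for algebraic groups. Their general classicality theorem for formally smooth ind-schemes needs a local finite type hypothesis, which loop spaces do not satisfy. As evidence they cite Drinfeld's local structure theorem for the underlying classical ind-scheme [Dr1, §6]. The conjecture is recalled in the introduction of [He], and I know of no earlier proof.

More is known for jets and arcs. Mustață proved that a local complete intersection (lci) variety has irreducible jet schemes exactly when it has rational singularities [Mu]. Docampo, Miller and Overton-Walker showed that derived jet and arc spaces of log canonical lci varieties are classical [DMO].

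### New results

**Theorem 1.** *Let $k$ be any Noetherian ring and $Z$ a smooth affine scheme over $k((t))$. Then $A\mapsto Z(A((t)))$ is classical. In particular, the Gaitsgory–Rozenblyum conjecture holds.*

In the remaining statements, $k$ is a field of characteristic zero and $Z$ is an affine lci scheme of finite type over $k$.

**Theorem 2.** *If $Z$ has rational singularities, then $LZ$ and $\mathcal LZ$ are classical.*

**Theorem 3.** *Suppose that $Z$ has rational singularities outside finitely many closed points, as happens when its singularities are isolated. The following are equivalent:*

1. *$Z$ has rational singularities;*
2. *$\mathcal LZ$ is classical;*
3. *$LU$ is classical for every affine open $U\subset Z$.*

**Corollary 4.** *An arbitrary affine lci scheme $Z$ has rational singularities if and only if, for every $s\ge0$ and every morphism $Z\to\mathbb A^s$, the generic fibre has classical formal loop space over $k(\mathbb A^s)$.*

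Thus loops behave differently from arcs. The node $xy=0$ and the cone over a smooth plane cubic have classical arc spaces, but their formal loop spaces are not classical.

I do not treat non-lci schemes. I also do not know whether the finiteness assumption in Theorem 3 can be removed.

### Method

Once a pole order is fixed, the equations of $LZ$ need not form a regular sequence, even for smooth $Z$. We must show that their Koszul homology dies as the pole order grows.

A depth estimate (§4) allows us to discard loops having high contact with the singular locus. On the remaining strata we use a finite-dimensional model (§5), adapted from Drinfeld's proof of the Grinberg–Kazhdan theorem [Dr2]. Local cohomology assembles the strata (§6). For the converse (§7), Grauert–Riemenschneider vanishing produces Koszul classes that never die.

## 2. Towers and Koszul complexes

Derived rings are animated commutative $k$-algebras, and $H_i$ denotes their homotopy groups. In characteristic zero we model them by commutative dg algebras in nonnegative homological degrees. We have $H_i(A((t)))=(H_iA)((t))$. Colimits of functors are taken pointwise. Colimits and retracts of classical functors are classical.

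A tower of modules is *pro-zero* if every term receives the zero map from some later term.

**Lemma 2.1.** *Let $\cdots\to D_2\to D_1$ be a tower of derived rings, and let $X=\operatorname{colim}\operatorname{Spec}D_b$.*

*(a) $X$ is classical if and only if every map $\operatorname{Spec}A\to X$ factors through the spectrum of a discrete ring. In this case $\{H_iD_b\}$ is pro-zero for every $i>0$.*

*(b) Suppose that each $D_b$ has bounded homology and that $\{H_iD_b\}$ is pro-zero for every $i>0$. Then $D_{b'}\to D_b$ factors through $D_{b'}\to H_0D_{b'}$ for $b'\gg b$. Hence $X$ is classical.*

*Proof.* (a) Every point of a left Kan extension comes from a discrete ring. Conversely, suppose that every point does. Then for each $b$ some transition map $D_{b'}\to D_b$ factors through a discrete ring. This gives the pro-vanishing. Interleaving these rings with the $D_b$ presents $X$ as a colimit of classical affine schemes.

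(b) Use the functorial Postnikov squares
$$\tau_{\le i}D\simeq\tau_{\le i-1}D\times_{H_0D\oplus H_iD[i+1]}H_0D .$$
For $i>0$, the map $\{H_0D_b\}\to\{H_0D_b\oplus H_iD_b[i+1]\}$ is an isomorphism of pro-objects. By induction, so is $\{\tau_{\le i}D_b\}\to\{H_0D_b\}$. Now map these pro-objects into a fixed $D_b$, which is $i$-truncated for some $i$. ∎

For an element $\sigma$ of a finite free $P$-module $E$, let $K(\sigma)$ be the ring of its derived zero locus. Its underlying complex is the Koszul complex $\bigwedge E^\vee$. An endomorphism $\tau$ of $E$ induces a map $K(\tau\sigma)\to K(\sigma)$, given by $\bigwedge\tau^\vee$.

**Lemma 2.2.** *Let $P$ be Noetherian and put $K_\ell=K(\tau^\ell\sigma)$. Suppose that for each prime $\mathfrak p$ there is a $\tau$-stable decomposition $E\otimes\widehat P_{\mathfrak p}=E'\oplus E''$ such that:*

- *$\tau$ is invertible on $E'$ and nilpotent on $E''/\mathfrak pE''$;*
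- *$K(\sigma')$ has no higher homology, where $\sigma=\sigma'+\sigma''$.*

*Then $K_{\ell'}\to K_\ell$ factors through $K_{\ell'}\to H_0K_{\ell'}$ for $\ell'\gg\ell$.*

*Proof.* Fix $\ell$ and $i>0$, and put $H=H_iK_\ell$. By primary decomposition, for some $N$ the map
$$H\longrightarrow\prod_{\mathfrak p\in\operatorname{Ass}H}H_{\mathfrak p}/\mathfrak p^NH_{\mathfrak p}$$
is injective.

Over $\widehat P_{\mathfrak p}$, the tower $K_\ell$ is quasi-isomorphic to the tower $C_\ell=H_0K(\sigma')\otimes K(\tau^\ell\sigma'')$. In degree $i$, the image of $C_{\ell'}\to C_\ell$ lies in $\mathfrak p^MC_\ell$, where $M\to\infty$ as $\ell'\to\infty$. Apply the Artin–Rees lemma to the submodule of cycles. It shows that $H_iK_{\ell'}$ maps to zero in $H_{\mathfrak p}/\mathfrak p^NH_{\mathfrak p}$ for large $\ell'$.

There are finitely many associated primes, so $\{H_iK_\ell\}$ is pro-zero. Apply Lemma 2.1(b). ∎

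Call a discrete ring *tame* if it is a polynomial ring, possibly in infinitely many variables, over a Noetherian $k$-algebra.

**Lemma 2.3.** *Let $T\to A$ be a map from a tame ring to a derived ring. Suppose that $g_1,\dots,g_r\in T$ become nilpotent in $H_0A$. Then the map factors through the tame ring $T/(g_1^N,\dots,g_r^N)$ for some $N$.*

*Proof.* Write $T=P[z]$, where $P$ is Noetherian and contains the $g_i$. Lemma 2.2 applies to $\sigma=(1,\dots,1)$ and $\tau=\operatorname{diag}(g_i)$, since either $E'=0$ or $\sigma'$ has a unit entry. For large $\ell$, the map $T\to A$ extends to $K_\ell[z]$. The map $T\to K_\ell[z]$ factors through $(H_0K_N)[z]$ for large $N$. ∎

### Presentations

We use Elkik's normal bundle construction in the following form [St, Tags 07CG and 07CH]. An affine lci scheme $Z$ over a field is a retract of a global complete intersection that is smooth over $Z$. A smooth affine scheme over any ring is a retract of a standard smooth one. So it suffices to prove Theorems 1 and 2 for such schemes.

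Let $Z\subset\mathbb A^n$ be a complete intersection, defined by $f=(f^1,\dots,f^c)$ with $c\geq1$ and $\deg f^i\le p$. Put
$$R_a=k[x_j:j\ge-a],\qquad x(t)=\sum_j x_jt^j,\qquad f(x(t))=\sum_jf_jt^j .$$
Here $x_j$ is an $n$-tuple and $f_j$ is a $c$-tuple. Let $O_a$ be the Koszul algebra over $R_a$ with generators $\xi_j$ for $j\ge-ap$, and $d\xi_j=f_j$. The scheme $Z$ is the derived fibre of $f$, and filtered colimits commute with fibre products. Therefore
$$LZ=\operatorname{colim}_a\operatorname{Spec}O_a .$$
The same holds if $f$ has coefficients in $k((t))$, after lowering the bound $-ap$ by a constant.

For fixed $a\geq 0$, let $X_a\subset LZ$ be the subfunctor on which the $x_j$ with $j<-a$ are nilpotent. Then $X_0=\mathcal LZ$ and $LZ=\operatorname{colim}X_a$. For $b>a$, let $D_b$ be the quotient of $O_b$ by the $b$-th powers of all entries of the $x_j$ with $j<-a$. Then
$$X_a=\operatorname{colim}_b\operatorname{Spec}D_b. \tag{2.1}$$
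Indeed, $\operatorname{colim}_N\operatorname{Spec}k[x]/x^N$ is the subfunctor of nilpotent elements of $\mathbb A^1$. Its fibre over a nilpotent $x\in H_0A$ is nonempty and has homotopy groups $(H_{i+1}A)[1/x]=0$.

We write $I$ for the nilpotent ideal of $D_b$ generated by the $x_j$ with $j<-a$.

## 3. Proof of Theorem 1

We may assume that $Z=V(f)\subset\mathbb A^n_{k((t))}$ is standard smooth. Let $\mathsf J$ be the Jacobian matrix with respect to the last $c$ variables. There is a polynomial identity
$$1=w\det\mathsf J+\sum_i w_if^i, \tag{3.1}$$
and the projection $\pi:Z\to\mathbb A^{n-c}$ is étale.

Let $\gamma\in Z(A((t)))$. Its coordinates define a map $R_a\to A$ for some $a$. Let $x$ be the universal loop over $R_a$. Choose $\ell\ge0$ bounding the pole orders of $w(x)$, of the $w_i(x)$, and of all Taylor coefficients of $f$ at $x$.

For an integer $M$, put $\bar R=R_a/(f_j:j<M)$. Only finitely many nonzero equations are imposed, and they vanish in $H_0A$. For $M>\ell$, identity (3.1) shows that $\mathsf J(x)$ is invertible over $\bar R((t))$. The pole order of its inverse is bounded by some $\ell'\ge0$ independent of $M$.

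The equation $f\big(x+(0,t^{\ell+\ell'}\zeta)\big)=0$ now takes the form
$$\zeta+H(\zeta)=-t^{-\ell-\ell'}\mathsf J(x)^{-1}f(x),$$
where $H$ has coefficients in $\bar R[[t]]$ and order at least two in $\zeta$. Fix $M$ so large that the right side is divisible by $t$. Hensel's lemma gives a unique solution $\zeta\in t\bar R[[t]]^c$. By uniqueness, it becomes zero over $H_0A$. We obtain $x'\in Z(\bar R((t)))$ such that $\pi(x')=\pi(x)$ and $x'$ agrees with $\gamma$ over $H_0A$.

By Lemma 2.3, $R_a\to A$ factors through a discrete quotient $T$ of $R_a$ which is a nilpotent thickening of $\bar R$. Since $\pi$ is étale, $x'$ lifts to $x''\in Z(T((t)))$ with $\pi(x'')=\pi(x)$.

The image of $x''$ and the point $\gamma$ agree in $\mathbb A^{n-c}(A((t)))$ and in $Z((H_0A)((t)))$. By étaleness, they agree in $Z(A((t)))$. Lemma 2.1(a) finishes the proof. ∎

## 4. A depth estimate

From now on $k$ is a field of characteristic zero. The hypotheses of Lemma 2.1(b) can be checked after a field extension, and classicality is preserved by field extension. We may therefore assume that $k$ is algebraically closed.

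Let $Z_m$ be the scheme of maps $\operatorname{Spec}k[t]/t^m\to Z$. We use two known results.

**(M)** [Mu, Theorem 0.1 and Proposition 1.4]. *An equidimensional lci scheme $Z$ has rational singularities if and only if, for every $m\ge1$, the part of $Z_m$ over the singular locus has dimension less than $m\dim Z$. In this case $Z_m$ has pure dimension $m\dim Z$, and the jets over the smooth locus are dense.*

Mustață assumes that $Z$ is integral. The conditions for $m=1,2$ force $Z$ to be normal, so his theorem applies to each component.

A *cylinder* in the arc space of a smooth variety is the preimage of a constructible set of jets. Its codimension is that of this set.

**(E)** [ELM, Theorem A, Theorem 2.1 and Proposition 1.1]. *Take a log resolution of finitely many nonzero ideals on a smooth variety, which is an isomorphism outside their zero loci. Let $E_i$ be the components of its normal crossing divisor, and let $\kappa_i-1$ be their coefficients in the relative canonical divisor. Let $\nu=(\nu_i)$ be nonnegative integers with $\bigcap_{\nu_i>0}E_i\neq\emptyset$. Then the arcs whose lifts have contact order $\nu_i$ with each $E_i$ form a cylinder $C_\nu$ of codimension $\sum\nu_i\kappa_i$. Every irreducible locally closed cylinder has a dense open subset contained in some $C_\nu$.*

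For the last assertion, note that a general arc of the cylinder has finite order along the product of the ideals. The result is stated over $\mathbb C$. Our applications concern only dimensions of jet loci, so the Lefschetz principle applies.

In §§4–6, $Z=V(f)$ is a complete intersection with rational singularities. For a given pole order $a$, substitute $y=t^ax$ and put
$$g(t,y)=t^{ap}f(t^{-a}y)\in k[t,y]^c. \tag{4.1}$$
Then $O_a$ is the Koszul algebra on the coefficients $g_j$, $j\geq0$, of $g(t,y(t))$. The maximal minors $\Delta$ of $\partial g/\partial y$ and $\delta$ of $\partial f/\partial x$ are related by $\Delta=t^{ac(p-1)}\delta$.

**Lemma 4.1.** *For fixed $a$, there are constants $\epsilon>0$ and $C$ such that, for all $m\ge e\ge0$, the set*
$$\Sigma_{m,e}=\{y(t):\operatorname{ord}g\ge m,\ \operatorname{ord}\Delta\ge e\text{ for every }\Delta\}$$
*has codimension at least $cm+\epsilon e-C$ in the arc space of $\mathbb A^n$.*

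*Proof.* On $\mathbb A^{1+n}$ with coordinates $(w,y)$, consider the ideals
$$\mathfrak a=(g(w,y)),\qquad\mathfrak s=\mathfrak a+(\text{all }\Delta(w,y)),\qquad(w).$$
Let $\alpha_i,\beta_i,\gamma_i$ be their orders along the divisors $E_i$ of a log resolution. Over $w\ne0$, the scheme $V(\mathfrak a)$ is isomorphic to $\mathbb G_m\times Z$, and $V(\mathfrak s)$ is its singular locus.

Suppose that $\gamma_i=0$. The cylinder attached to the $i$-th unit vector has codimension $\kappa_i$. Its arcs lie in $w\neq0$ and have order $\alpha_i$ along $\mathfrak a$. By (M), $\kappa_i\ge c\alpha_i$, with strict inequality if $\beta_i>0$.

There are finitely many divisors. So we can choose first $\epsilon>0$ and then $C'$ such that
$$\kappa_i\ge c\alpha_i+\epsilon\beta_i-C'\gamma_i\quad\text{for all }i .$$
By (E), the cylinder
$$\{\operatorname{ord}w=1,\ \operatorname{ord}\mathfrak a\ge m,\ \operatorname{ord}\mathfrak s\ge e\}$$
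has codimension at least $cm+\epsilon e-C'$. The reparametrization $(w(t),y(t))\mapsto(w(t),y(w(t)))$ identifies $\{\operatorname{ord}w=1\}\times\Sigma_{m,e}$ with this cylinder. Take $C=C'+1$. ∎

Keep $a$ fixed and put $j_0=-ac(p-1)$. Let $\delta_j$ be the coefficient of $t^j$ in $\delta(x(t))$. These elements of $R_b$ are compatible as $b$ varies, and $\delta_j\in I$ for $j<j_0$.

List all the $\delta_j$ with $j\ge j_0$, for all minors, in order of nondecreasing $j$. Call the list $h_1,h_2,\dots$. For a complex $M$ of $R_b$-modules, put
$$\Gamma_rM=M\otimes\bigotimes_{i=1}^r\big(R_b\to R_b[1/h_i]\big),$$
where each factor lies in homological degrees $0$ and $-1$.

**Proposition 4.2.** *Each $D_b$ has bounded homology. For each $b$, there is an $r$ such that $H_i\Gamma_rD_b=0$ for all $i>0$.*

*Proof.* Let $K^{(m)}$ be the Koszul complex over $R_a$ on $g_0,\dots,g_{m-1}$, so that $O_a=\operatorname{colim}K^{(m)}$. Given $e$, take $r$ so large that $h_1,\dots,h_r$ include the first $e$ coefficients of every $\Delta$. Let $m\ge e$, and let $\check C$ be the extended Čech complex of $R_a$ on $h_1,\dots,h_r,g_0,\dots,g_{m-1}$.

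Inverting an entry of one of these $g_j$ makes $K^{(m)}$ acyclic. Hence $\Gamma_rK^{(m)}\simeq K^{(m)}\otimes\check C$.

Everything here is defined over a polynomial ring in finitely many variables, where local cohomology vanishes below the codimension. By Lemma 4.1, $\check C$ has homology only in degrees at most $-(cm+\epsilon e-C)$. The free complex $K^{(m)}$ lies in degrees $[0,cm]$. Passing to the colimit over $m$ gives
$$H_i\Gamma_rO_a=0\quad\text{for }i>C-\epsilon e .$$
The case $r=e=0$ shows that $O_a$ is bounded.

Finally, $D_b/I$ is the tensor product of $O_a$ with the exterior algebra on the finitely many $\xi_j$ with $-bp\le j<-ap$. The $I$-adic filtration therefore exhibits $D_b$ as a finite extension of shifts of $O_a$. Both assertions follow, the second by taking $e$ large. ∎

## 5. Loops on which a Jacobian minor has finite order

Fix any pole order $b$, and define $g$ by (4.1) with $b$ in place of $a$. Let $\Delta$ be one maximal minor of $\partial g/\partial y$. We omit $t$ from the notation. For a dg algebra $A$, a pair $y\in A_0((t))^n$, $\xi\in A_1((t))^c$ with $d\xi=g(y)$ defines a point of $LZ(A)$.

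**Proposition 5.1.** *Let $A$ be a dg algebra and $J\subset A_0$ an ideal such that every $A_i$ is $J$-adically complete and separated. Let $y\in A_0[[t]]^n$ and $\xi\in A_1[[t]]^c$ satisfy $d\xi=g(y)$. Suppose that the coefficients of $1,\dots,t^{e-1}$ in $\Delta(y)$ lie in $J$, and that the coefficient of $t^e$ is a unit.*

*Then the point $(y,\xi)\in LZ(A)$ comes from $LZ(T)$ for some map $T\to A$ with $T$ tame.*

*Proof.* **Step 1: Newton's method.** The adjugate matrix gives a polynomial $n\times c$ matrix $\mathsf M$ with $(\partial g/\partial y)\mathsf M=\Delta\cdot\mathrm{id}$. Taylor's formula gives a polynomial identity
$$g(y+\Delta\mathsf M\zeta)=g(y)-\Delta^2\phi(y,\zeta),\qquad\phi(y,\zeta)\equiv-\zeta\pmod{(\zeta)^2}. \tag{5.1}$$

For a dg algebra $B$, call an element of $B((t))^c$ *small* if its coefficients of $t^j$, $j\le0$, are nilpotent in $H_0B$. For $y\in B[[t]]^n$, the map $\phi(y,-)$ is a self-equivalence of the space of small elements. On $\pi_0$, this follows from $t$-adic Hensel's lemma modulo a nilpotent ideal, followed by unique lifting across that ideal. On higher homotopy groups the map is given by the Jacobian matrix of $\phi$, which is invertible at small elements.

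Let $\mathcal N(B)$ be the space of triples $(y,\eta,\chi)$, where $y\in B[[t]]^n$, $\eta\in B((t))^c$, and $\chi$ is a nullhomotopy of $g(y)-\Delta(y)^2\eta$ in $B((t))^c$. Let $\mathcal N^{\rm sm}\subset\mathcal N$ be the subfunctor where $\eta$ is small. Solving $\phi(y,\zeta)=\eta$ and using (5.1) gives a natural map
$$\mathcal N^{\rm sm}\longrightarrow LZ,\qquad(y,\eta,\chi)\longmapsto(y+\Delta\mathsf M\zeta,\chi).$$
It sends $(y,0,\xi)$ to $(y,\xi)$. It therefore suffices to lift $(y,0,\xi)$ to $\mathcal N^{\rm sm}(T)$ for a tame $T$.

For fixed $y$, the triples form a homotopy fibre of the linear map $\Delta(y)^2$. Consequently, for $\vartheta\in A_1((t))^c$,
$$(y,\ d\vartheta,\ \xi-\Delta(y)^2\vartheta)\ \simeq\ (y,0,\xi)\quad\text{in }\mathcal N(A). \tag{5.2}$$

**Step 2: a finite-dimensional model.** Weierstrass preparation gives $\Delta(y)=qu$, where $u$ is a unit, $q$ is monic of degree $e$, and $q\equiv t^e\pmod J$. Weierstrass division by $q$, $tq$, $q^2$ or $tq^2$ exists and is unique in every $A_i[[t]]$. Write
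$$y=\bar y+tq^2z,\qquad\deg\bar y\le2e .$$
Then $\Delta(\bar y)=qv$ with $v\equiv u\pmod{tq}$. By uniqueness of division, $v$ is a polynomial. It is invertible modulo $tq$.

Let $P$ be the finite type $k$-algebra representing the following data:

- a vector $\bar y$ of $n$ polynomials of degree at most $2e$;
- a monic divisor $q$ of $\Delta(\bar y)$, of degree $e$, whose cofactor $v$ is invertible modulo $tq$.

The scheme $\operatorname{Spec}P$ is étale over the affine space of all $\bar y$. Indeed, the derivative with respect to $q$ of the remainder of $\Delta(\bar y)$ is multiplication by $-v$ modulo $q$.

Let $P[z]$ be the polynomial ring on the coefficients of a vector $z$ of $n$ power series. We have a map $P[z]\to A_0$ carrying the universal series $y=\bar y+tq^2z$ to the given one. Over $P[z]$ we still have $\Delta(y)=qu$, with $u\in P[z][[t]]$ a unit, because $u(0)=v(0)$.

Put $E=(P[t]/q^2)^c$. Let $\sigma\in E$ be the class of $g(\bar y)$, and let $\tau$ be multiplication by $t$.

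**Step 3: Lemma 2.2 applies to $(E,\tau,\sigma)$.** Over $\widehat P_{\mathfrak p}$, factor $q=q'q''$ into monic polynomials, with $q'(0)$ a unit and $q''$ congruent to a power of $t$. This gives the required decomposition of $E$, with
$$\sigma'=g(\bar y)\bmod q'^2 .$$
Put $e'=\deg q'$. Let $P'$ be the étale $P$-algebra representing factorizations of these degrees with $q'$ coprime to $tq''$. It is smooth over $k$, and $\widehat P_{\mathfrak p}$ is flat over it. Since $\sigma'$ has $2ce'$ entries, it suffices to show that its zero locus in $\operatorname{Spec}P'$ has codimension at least $2ce'$.

At a closed point of that locus, write $q'=\prod_{i=1}^r(t-s_i)^{m_i}$, with the $s_i$ distinct and nonzero. Then
$$\operatorname{ord}_{s_i}g(\bar y)\ge2m_i,\qquad\operatorname{ord}_{s_i}\Delta(\bar y)=m_i .$$
Thus the jet of $t^{-b}\bar y$ at $s_i$ lies in the subset of $Z_{2m_i}$ on which $\delta$ has order exactly $m_i$.

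This subset is nowhere dense. Indeed, by (M), a general jet is centred at a general point of a component of $Z$. Along such a jet, $\delta$ is either invertible or zero. The subset therefore has codimension at least $2cm_i+1$ among the jets of $\mathbb A^n$.

For fixed $s_i$, the linear map sending $\bar y$ to these $r$ jets is surjective, since $\sum2m_i\le2e$. So the possible $\bar y$ form a set of codimension at least $2ce'+r$. Allowing the $r$ points $s_i$ to move leaves codimension at least $2ce'$. There are finitely many choices of $(m_i)$, and $\operatorname{Spec}P'$ is étale over the space of $\bar y$. This proves the required bound.

**Step 4: conclusion.** Let $K_\ell=K(\tau^\ell\sigma)$. Over $P[z]$, write
$$t^\ell g(y)=\sigma_\ell+q^2\lambda_\ell ,$$
where $\sigma_\ell$ is the representative of $\tau^\ell\sigma$ of degree less than $2e$, and $\lambda_\ell$ is a vector of power series. The Koszul generators of $K_\ell$ are the coefficients of a polynomial vector $\rho_\ell$ with $d\rho_\ell=\sigma_\ell$. We obtain a point
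$$(y,\ t^{-\ell}u^{-2}\lambda_\ell,\ t^{-\ell}\rho_\ell)\in\mathcal N(K_\ell[z]). \tag{5.3}$$

In $A_1[[t]]^c$, divide $t^\ell\xi=\bar\rho_\ell+q^2\theta_\ell$, with $\deg\bar\rho_\ell<2e$. Apply $d$ and use uniqueness of division. This gives $d\bar\rho_\ell=\sigma_\ell$ and $d\theta_\ell=\lambda_\ell$.

Hence $\rho_\ell\mapsto\bar\rho_\ell$ defines maps $K_\ell[z]\to A$. They are compatible as $\ell$ varies, because $\bar\rho_\ell$ is the remainder of $t^\ell\bar\rho_0$. By (5.2) with $\vartheta=t^{-\ell}u^{-2}\theta_\ell$, the point (5.3) maps to the component of $(y,0,\xi)$.

By Step 3, for large $\ell$ the map $K_\ell[z]\to K_0[z]\to A$ factors through the tame ring $(H_0K_\ell)[z]$. The series $t^{-\ell}u^{-2}\lambda_\ell$ has finitely many nonzero coefficients in degrees at most $0$, and they vanish in $H_0A$. By Lemma 2.3, the map factors further through a tame ring $T$ in which they are nilpotent. The image of (5.3) in $\mathcal N(T)$ is the required small lift. ∎

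## 6. Proof of Theorem 2

Fix $a$, and use the tower (2.1) and the sequence $h_1,h_2,\dots$ of §4. Put
$$S_rM=(\Gamma_rM)[1/h_{r+1}].$$
If $M$ is a discrete module, then $S_rM$ has no homology in positive degrees.

**Lemma 6.1.** *For every $r\ge0$ and $i>0$, the tower $\{H_iS_rD_b\}_b$ is pro-zero.*

*Proof.* Fix $b$. Let $A$ be the degreewise completion of $D_b[1/h_{r+1}]$ along the finitely generated ideal $J=I+(h_1,\dots,h_r)$. We first check that
$$S_rD_b\xrightarrow{\ \sim\ }S_rA. \tag{6.1}$$
Each term $F$ of $D_b[1/h_{r+1}]$ is free over a Noetherian subring $N$ containing $h_{r+1}^{\pm1}$ and the generators of $J$. Its completion $\widehat F$ is flat over $N$, and $F/J^mF=\widehat F/J^m\widehat F$ for all $m$. The homology modules of the Čech complex $\Gamma_rN$ are $J$-power torsion. Tensoring them with $F$ or with $\widehat F$ therefore gives the same result. Since the Čech complex has finite length, (6.1) follows.

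Write $h_{r+1}=\delta_j$. All earlier coefficients of this minor lie in $J$, and $\delta_j$ is a unit in $A$. By Proposition 5.1, the tautological point of $LZ(A)$ comes from a tame ring $T$.

By Lemma 2.3, we may assume that the finitely many nonzero coordinates $x_l\in T^n$ with $l<-a$ are nilpotent. The point then lies in $X_a(T)$. By (2.1), for large $b'$ the composite $D_{b'}\to D_b\to A$ is homotopic to a composite
$$D_{b'}\longrightarrow T\longrightarrow A .$$
Apply $S_r$ to these $R_{b'}$-modules. By (6.1), the map $H_iS_rD_{b'}\to H_iS_rD_b$ factors through $H_iS_rT=0$. ∎

Let $Q_rM$ be the cone of $\Gamma_rM\to M$. We have $Q_0=0$, and there are functorial exact triangles
$$S_rM\longrightarrow Q_{r+1}M\longrightarrow Q_rM .$$
By Lemma 6.1 and induction on $r$, the tower $\{H_iQ_rD_b\}_b$ is pro-zero for all $r$ and all $i>0$.

Given $b$, choose $r$ as in Proposition 4.2. Then $H_iD_b\to H_iQ_rD_b$ is injective for $i>0$. Hence $H_iD_{b'}\to H_iD_b$ is zero for large $b'$.

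Each $D_b$ is bounded, so $X_a$ is classical by Lemma 2.1(b). Therefore $\mathcal LZ=X_0$ and $LZ=\operatorname{colim}X_a$ are classical. ∎

## 7. The converse

In Theorem 3, condition (1) implies (2) and (3) by Theorem 2.

### Proof that (2) implies (1)

Classicality of $\mathcal LZ$ passes to a principal open subset $U=\{\varphi\ne0\}$. Indeed, $\mathcal LU\subset\mathcal LZ$ is defined by inverting the constant coefficient of $\varphi(x)$, so we can localize the discrete ring in Lemma 2.1(a).

Suppose that (2) holds and (1) fails. After shrinking, we may assume that $Z=V(f)\subset\mathbb A^n$ is a complete intersection whose only non-rational point is the origin. Since the origin is singular, a linear change of the equations arranges that $f^1$ vanishes there to order at least two.

Use the tower $D_b$ with $a=0$. By Lemma 2.1(a), we can fix $b$ such that
$$H_1D_b\longrightarrow H_1D_1\quad\text{is zero}. \tag{7.1}$$
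Put $R=R_0$, graded by giving $x_j$ weight $j$. Write $f_j\in R$ for the arc equations, and $\tilde f_j$ for the loop equations in the degree zero part of $D_b$. Set
$$V=R/(f_j:j\ge0),\qquad\mathfrak b_N=(x_0,\dots,x_{N-1})\subset R.$$

We use the following observation twice.

**(W)** Let $M_0\to M_1\to\cdots$ be graded maps of nonnegatively graded $R$-modules, not all zero. Suppose that the kernel of each $M_s\to M_{s+1}$ is $\psi_sM_s$, with $\psi_s$ homogeneous of positive weight. Then $\operatorname{colim}M_s\ne0$.

Indeed, all the maps are injective in the least weight occurring in any $M_s$.

**Step 1: the arc equations form a regular sequence.** By Taylor's formula, the assignments
$$x_j\mapsto\frac1{j!}\frac{d^j}{dt^j}x(t),\qquad\xi_j\mapsto\frac1{j!}\frac{d^j}{dt^j}\xi(t)$$
define a dg algebra map $O_0\to D_b((t))$. Taking the coefficient of $t^0$ gives a chain map $O_0\to D_b$. It is a section of the map $D_b\to O_0$ that kills all generators of negative index. The latter factors through $D_1$, so (7.1) gives $H_1O_0=0$.

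Starting with $f_0$, adjoin the entries of $f_1,f_2,\dots$ to the Koszul complex one at a time. When an entry $\psi$ is adjoined, the map on $H_1$ has kernel $\psi H_1$. By (W), all these groups $H_1$ vanish. Thus the entries form a regular sequence. In particular, $O_0\simeq V$, and every
$$G_m=k[x_0,\dots,x_{m-1}]/(f_0,\dots,f_{m-1})$$
is a complete intersection.

**Step 2: for every $N$, there are $m\ge N$ and a component $W$ of $\operatorname{Spec}G_m$ with $0\in W\subset V(\mathfrak b_N)$.**

Apply (M) to $Z$ and to $Z\smallsetminus\{0\}$. Together with Step 1, it shows that some $Z_{m_0}$ has a component lying over the origin. The corresponding cylinder in the arc space of $\mathbb A^n$ has codimension $cm_0$.

Apply (E) to the ideal $(f)$ and the maximal ideal of the origin. We obtain a cylinder $C_\nu$ of codimension at most $cm_0$, on which $\operatorname{ord}f\ge m_0$ and $\operatorname{ord}x\ge1$. Put $m=Nm_0$. Then $C_{N\nu}$ has codimension at most $cm$, and on it $\operatorname{ord}f\ge m$ and $\operatorname{ord}x\ge N$.

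By Step 1, the closure of its image in $Z_m$ contains a component $W$, and $W\subset V(\mathfrak b_N)$. This component is stable under $t\mapsto\lambda t$, so it contains the zero jet.

**Step 3: $\operatorname{Ann}_V(\mathfrak b_N)\ne0$ for every $N$.**

A minimal prime of a Noetherian ring has nonzero annihilator. So Step 2 gives a nonzero element of $R/(f_0,\dots,f_{m-1})$ killed by $\mathfrak b_N$. Impose the remaining equations one at a time. Each is a nonzerodivisor of positive weight, so (W) applies to the successive annihilators of $\mathfrak b_N$.

**Step 4: an extension property.** Take $m$ and $W$ as in Step 2. Put $G=G_m$, and let $\mathfrak m\subset G$ be the ideal of the zero jet. We claim:

> Every $G$-linear map $\mathfrak m\to V$ agrees on $(x_0,\dots,x_{N-1})G$ with multiplication by an element of $V$.

Equivalently, $\operatorname{Ext}^1_G(k,V)\to\operatorname{Ext}^1_G(G/\mathfrak b_N,V)$ is zero. The argument follows Roberts' use of Cohen–Macaulay complexes [Ro], and is modelled on the vanishing theorem for maps of Tor [HH].

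Let $\widetilde W\to W$ be a resolution of singularities and put $F=R\Gamma(\widetilde W,\mathcal O)$. A point of $\widetilde W$ over $0$ gives a factorization $G/\mathfrak b_N\to F\to k$. It suffices to show that $\operatorname{Ext}^1_G(F,V)=0$.

We have $\omega_G\cong G$ and $\dim\widetilde W=\dim G$. Grothendieck duality gives
$$R\operatorname{Hom}_G(F,G)\simeq R\Gamma(\widetilde W,\omega_{\widetilde W}).$$
By Grauert–Riemenschneider vanishing, this is a module in degree zero. If a module $M$ has finite flat dimension, then
$$R\operatorname{Hom}_G(F,M)\simeq R\operatorname{Hom}_G(F,G)\otimes^L_GM,$$
so $\operatorname{Ext}^1_G(F,M)=0$. By Step 1, $V$ is a filtered colimit of such modules. Since $F$ has bounded coherent cohomology, $\operatorname{Ext}^1_G(F,-)$ commutes with this colimit. The claim follows.

**Step 5: lifting annihilators.** Let $\widetilde V$ be the quotient of the degree zero part of $D_b$ by the $\tilde f_j$ with $j\ge0$. Filter the Koszul complex on these equations by powers of $I$. Step 1 shows that it resolves $\widetilde V$. It also shows that each $I^s\widetilde V/I^{s+1}\widetilde V$ is, as an $R$-module, a finite direct sum of copies of $V$.

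A monomial of $\tilde f_j$ has at most $p$ factors. Their indices are at least $-b$ and sum to $j$, so each is less than $j+bp$. If $j\ge0$, some index is nonnegative. The same is true if $j=-1$ and there are at least two factors. Therefore
$$\tilde f_j-f_j\in I\,\mathfrak b_{j+bp}\quad(j\ge0),\qquad\tilde f^1_{-1}\in(\mathfrak b_{bp}). \tag{7.2}$$

We prove the following by induction on $s\ge1$:

> For every $N$, some element of $\widetilde V/I^s\widetilde V$ is killed by $\mathfrak b_N$ and has nonzero image in $V$.

The case $s=1$ is Step 3. Assume the assertion for $s$. Given $N$, choose $m$ as in Step 2. Take an element of $\widetilde V/I^s\widetilde V$ that is killed by $\mathfrak b_{m+bp}$ and has nonzero image in $V$. Lift it to $v\in\widetilde V/I^{s+1}\widetilde V$.

Put $M=I^s\widetilde V/I^{s+1}\widetilde V$, so that $\mathfrak b_{m+bp}\,v\subset M$. For $0\le j<m$, (7.2) gives
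$$f_jv=(f_j-\tilde f_j)v\in IM=0 .$$
Thus multiplication by $v$ defines a $G_m$-linear map $\mathfrak m\to M$. By Step 4, it agrees on $x_0,\dots,x_{N-1}$ with multiplication by some $v'\in M$. The element $v-v'$ is killed by $\mathfrak b_N$ and has the same image in $V$ as $v$. This completes the induction.

**Step 6: the contradiction.** Since $I$ is nilpotent, there is $v\in\widetilde V$ that is killed by $\mathfrak b_{bp}$ and has nonzero image $\bar v\in V$. By (7.2), $\tilde f^1_{-1}v=0$.

The algebra $D_b$ is quasi-isomorphic to the Koszul algebra over $\widetilde V$ on the $\tilde f_j$ with $j<0$. Compatibly, $D_1$ is quasi-isomorphic to $V\otimes\bigwedge(\xi_{-p},\dots,\xi_{-1})$ with zero differential. The cycle $v\,\xi^1_{-1}$ maps to the nonzero class $\bar v\,\xi^1_{-1}$. This contradicts (7.1). ∎

### Proof that (3) implies (1)

Every point of $Z$ has an affine open neighbourhood $U$ whose coordinate ring is generated by finitely many units and their inverses. To obtain one, translate the coordinates and invert them.

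For a discrete ring $T$, the $t$-adic order of a unit of $T((t))$ is locally constant on $\operatorname{Spec}T$. This is because the orders of the unit and of its inverse are both upper semicontinuous. The subfunctor $\mathcal LU\subset LU$ is the locus where the chosen units have order zero, so it is open and closed.

By Lemma 2.1(a), classicality of $LU$ implies that of $\mathcal LU$. The implication just proved shows that $U$ has rational singularities. This completes the proof of Theorem 3. ∎

### Proof of Corollary 4

The local rings of a generic fibre are local rings of $Z$. So Theorem 2 gives one direction.

Conversely, suppose that the closed non-rational locus $S\subset Z$ is nonempty, of dimension $s$. Extend a Noether normalization $S\to\mathbb A^s$ to a morphism $Z\to\mathbb A^s$. Its generic fibre is an affine lci scheme whose non-rational locus is finite and nonempty. By Theorem 3, its formal loop space is not classical. ∎

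**Remark.** Condition (3) of Theorem 3 cannot be restricted to $U=Z$. For the node $xy=0$, the jet schemes have the expected dimension and $O_a\cong O_0$ by homogeneity, so $LZ$ is classical. By Theorem 3, some affine open subset of the node has a non-classical loop space.
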